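\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\def\Db{\mathbf{D}^b}
\def\Dsg{\mathbf{D}_{\rm Sg}}
\def\Perf{\operatorname{Perf}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\operatorname{RHom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\gr{\operatorname{gr}}
\def\HH{\mathrm{HH}}
\def\lten{\otimes^{\mathbf L}}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\bC{\mathbf C}
\def\bZ{\mathbf Z}
\def\LL{\mathbb L}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
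\def\wt{\widetilde}
\def\wh{\widehat}
\def\lto{\longrightarrow}

\title[Recovering formal completions]{Recovering formal completions from
categories of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex isolated singularity whose tangent cone is normal and
Gorenstein with positive $a$-invariant is determined, up to Kn\"orrer
periodicity, by its dg category of singularities. The dimension and the
codimension are arbitrary, and no grading is assumed. We also show that for all
Gorenstein isolated singularities of a given dimension the category determines
the non-rational locus as a scheme, and hence the geometric genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\mathbb C$, and let $X$ be a variety over $k$ or the spectrum of a
complete local noetherian $k$-algebra. We regard the bounded derived category of
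coherent sheaves $\Db(X)$ and its subcategory $\Perf(X)$ of perfect complexes as
$k$-linear dg categories.

\begin{definition}
The dg category of singularities $\Dsg(X)$ is the dg quotient
$\Db(X)/\Perf(X)$. We write $\cC_X$ for its idempotent completion, or $\cC_R$
if $X=\Spec R$. An equivalence between such categories always means a
$k$-linear quasi-equivalence.
\end{definition}

Orlov proved that $\cC_X$ depends only on the formal completion of $X$ along the
singular locus (\cite{Or}, Th.~2.10). Suppose that $X$ has a single singular
point, with completed local ring $R$. Then the inverse image functor
$\cC_X\to\cC_R$ is an equivalence, and both categories are generated by the
residue field (\cite{Or}, Prop.~2.7). The converse problem is to recover $R$
from $\cC_R$.

This cannot always be done. By Kn\"orrer periodicity, the hypersurfaces $f=0$
and $f+z_1^2+z_2^2=0$ have equivalent categories. There are further equivalences
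between non-Gorenstein rings; they are listed in \cite{Ka}.

For isolated hypersurface singularities the problem is solved. Hua and Keller
\cite{HK,Ke2} identified $\HH^0(\cC_R)$ with the Tjurina algebra. By the
Mather--Yau theorem, this algebra and the dimension determine $R$. Earlier
results for $\mathbb Z/2$-graded categories are due to Dyckerhoff \cite{Dy} and
Efimov \cite{Ef2}. Kalck \cite{Ka} showed that Gorenstein isolated singularities
of different dimensions have equivalent categories only if they are
hypersurfaces related by Kn\"orrer periodicity. This leaves the case of
Gorenstein singularities of equal dimension and higher codimension. The method
of \cite{HK} does not apply to them. The algebra $\HH^0(\cC_R)$ need not be a
quotient of $R$, and the pencil of equations used by Mather and Yau has no flat
analogue for a general ideal.

Our purpose is to solve this problem under a positivity condition on the
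canonical class. Let $\bar R=\bigoplus\m^i/\m^{i+1}$ be the ring of the tangent
cone of $(R,\m)$. We say that $R$ satisfies condition {\sf (GT)} if it is an
isolated singularity with residue field $k$, and $\bar R$ is normal and
Gorenstein with $\omega_{\bar R}\cong\bar R(a)$ for some $a\ge1$. Such a ring is
Gorenstein of dimension at least two, and the exceptional divisor $\Proj\bar R$
of its blow-up has ample canonical sheaf $\cO(a)$.

We prove that if $R$ satisfies (GT) and is not a hypersurface, then every
complete local $k$-algebra $S$ with $\cC_S\simeq\cC_R$ is isomorphic to $R$
(Theorem \ref{main}). Nothing is assumed about $S$. The ring $R$ need not be
quasi-homogeneous or a complete intersection, and all the higher order terms of
its equations are recovered together with the tangent cone. This is a local
counterpart of the Bondal--Orlov reconstruction theorem \cite{BO}. On the way we
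show that for any Gorenstein isolated singularity of given dimension $d\ge2$ the
category determines the quotient of $R$ by its multiplier ideal (Theorem
\ref{mult}). We do not settle the reconstruction problem for all Gorenstein
isolated singularities. In particular, rational singularities do not satisfy
(GT).

The proof uses coordinates on $S$ to define a curved deformation of the
category, whose center is the whole ring $S$ (Corollary \ref{center}). A
K-theoretic argument shows that these coordinates agree to first order with
those of $R$. Degenerating to the tangent cone, we then present $S$ as a
deformation of $R$ that does not change the category. Finally, we show that
such a deformation is trivial by restricting it to the smooth locus.

\section{Hochschild complexes and curved deformations}

Let $\Lambda$ be either $k$ or the graded ring $k[t]$. Let $A$ be a commutative
noetherian $\Lambda$-algebra, free as a $\Lambda$-module, with an augmentation
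$A\to\Lambda$ with kernel $\n$. Denote by $\wh A$ the $\n$-adic completion. If
$A$ is graded, we call the grading the weight, and we form all Hom complexes,
products and completions weight by weight. We write $C(B,M)$ for the Hochschild
cochain complex over $\Lambda$, and $C(B)=C(B,B)$.

Take a free resolution $F\to\Lambda$ over $A$ and put
$$
E=\End_A(F),\qquad F^*=\Hom_A(F,A),\qquad I=F\otimes_AF^*.
$$
Let $G=G_A$ be the dg algebra of endomorphisms of $\Lambda$ in the quotient
$\Db(A)/\Perf(A)$. The construction of the dg quotient \cite{Dr} gives a
triangle of $E$-bimodules
\begin{equation}\label{tate}
I\lto E\lto G.
\end{equation}
If $\Lambda=k[t]$, we replace $E$ and $G$ by semi-free dg $A$-algebras, so that
they are free over $\Lambda$. If $A$ is an isolated singularity and $\Lambda=k$,
then $\Perf(G)\simeq\cC_A$. The following facts are known (see \cite{DGI,Ef1}).

\begin{lemma}\label{double}
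We have $\RHom_E(F,F)\cong\wh A$ and $G\lten_EG\cong G$.
\end{lemma}

\begin{proof}
The natural maps
$$
N\lto\RHom_E(\RHom_A(N,F),F),\qquad \RHom_A(F,N)\lten_EF\lto N
$$
are isomorphisms for $N=F$. Hence they are isomorphisms for the Koszul complex
on generators of $\n$, which lies in the thick subcategory generated by $F$. So
for $N=A$ they become isomorphisms after tensoring with this Koszul complex. The
target of the first map is derived $\n$-complete, which gives the first
assertion. Since $F$ is $\n$-torsion, the second map gives
$I\lten_EF\cong F$. Thus $G\lten_EF=0$ and $G\lten_EI=0$.
\end{proof}

We recall a construction of Keller \cite{Ke1}. A dg $B'$-$B$-bimodule $M$
defines a triangular dg category $\cT$ with two objects. The restriction maps
$C(B)\leftarrow C(\cT)\to C(B')$ preserve the cup product and the brace
operations. They present $C(\cT)$ as the homotopy fiber product of $C(B)$ and
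$C(B')$ over $\RHom_{B'\otimes B^{op}}(M,M)$. In particular, the first map is a
quasi-isomorphism if $B'\cong\RHom_B(M,M)$. Applying this to the bimodules $F$
and $G$, we get maps
\begin{equation}\label{zigzag}
C(A)\stackrel{\sim}{\longleftarrow}C(\cT_1)\lto C(E)
\stackrel{\sim}{\longleftarrow}C(\cT_2)\lto C(G).
\end{equation}
In the derived category, the two arrows pointing to the right are identified
with $C(A)\to C(A,\wh A)$ and $C(E)\to C(E,G)$. The next statement is a local
form of Keller's description of singular Hochschild cohomology \cite{Ke2}.

\begin{proposition}\label{triangle}
Suppose that $A$ is of finite type and Gorenstein of relative dimension $d$ over
$\Lambda$, with relative dualizing module $\omega$. Then there is a triangle of
complexes of $A$-modules
$$
\omega^{-1}\lten_{A^e}\wh A\,[-d]\lto C(A,\wh A)\lto C(G).
$$
Its first arrow is the canonical map
$\RHom_{A^e}(A,A^e)\lten_{A^e}\wh A\to\RHom_{A^e}(A,\wh A)$, and its second
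arrow is given by (\ref{zigzag}).
\end{proposition}

\begin{proof}
Put $A^!=\RHom_{A^e}(A,A^e)$. The diagonal is flat over the second factor of
$A^e$, and $A^e$ has Gorenstein fibers over this factor. By Grothendieck
duality, $A^!\cong\omega^{-1}[-d]$, and the formation of $A^!$ commutes with
base change in the second factor.

Consider $H=\Hom_\Lambda(F,F)\simeq F\otimes_\Lambda\Hom_\Lambda(F,\Lambda)$,
with its commuting actions of $E^e$ and $A^e$. We have $\RHom_{A^e}(A,H)=E$.
Base change gives
$$
A^!\lten_A\Hom_\Lambda(F,\Lambda)\stackrel{\sim}{\lto}
\RHom_{A^e}(A,\,A\otimes_\Lambda\Hom_\Lambda(F,\Lambda))=F^*.
$$
Tensoring with $F$, we see that the canonical map
$A^!\lten_{A^e}H\to\RHom_{A^e}(A,H)$ is the map $I\to E$.

Now apply the functor $C(E,-)$ to (\ref{tate}). It commutes with
$\RHom_{A^e}(A,-)$, and it sends $H$ to $\wh A$ by Lemma \ref{double}. The cone
of $\Lambda\to E$ is equivalent to a complex of free $\Lambda$-modules in
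degrees $\ge1$. So the normalized bar complex shows that $C(E,-)$ preserves
upper bounds on cohomological degrees. Since $A^!$ has a bounded above
resolution by free $A^e$-modules of finite rank, it follows that
$C(E,A^!\lten_{A^e}H)\cong A^!\lten_{A^e}\wh A$.
\end{proof}

Hochschild complexes are shifted dg Lie algebras. We keep the Hochschild
degrees, so that Maurer--Cartan elements have degree $2$. An element $g$ of
degree $1$ acts on them by the gauge transformation
\begin{equation}\label{gauge}
e^g\cdot\mu=e^{\operatorname{ad}g}\mu-
\frac{e^{\operatorname{ad}g}-1}{\operatorname{ad}g}\,\delta g.
\end{equation}
We need the following form of the Goldman--Millson theorem \cite{GM}.

\begin{lemma}\label{lift}
Let $\phi:\mathfrak a\to\mathfrak b$ be a morphism of shifted dg Lie algebras
with complete filtrations indexed by $p\ge1$, and let $\mu\in\mathfrak b$ be a
Maurer--Cartan element. Suppose that the class of $\mu$ in
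$H^2(\operatorname{Cone}\gr^1\phi)$ is zero and that
$H^2(\operatorname{Cone}\gr^p\phi)=0$ for $p\ge2$. Then $\mu$ is gauge
equivalent to the image of a Maurer--Cartan element of $\mathfrak a$. If
$\gr\phi$ is a quasi-isomorphism, this element is unique up to gauge
equivalence.
\end{lemma}

\begin{proof}
Suppose that, modulo the $p$-th term of the filtration, $\nu\in\mathfrak a$
satisfies the Maurer--Cartan equation and $\mu\equiv\phi(\nu)$. The pair
$(\mu-\phi(\nu),\,\delta\nu+\frac12[\nu,\nu])$ is a $2$-cocycle in the cone of
$\gr^p\phi$. A primitive of it consists of a gauge transformation and a
correction to $\nu$, both of order $p$, which improve the two congruences by one
step. The process converges. The last assertion is the usual Goldman--Millson
theorem.
\end{proof}

If $\mu$ is a topologically nilpotent Maurer--Cartan element in a Hochschild
complex, then the cohomology of $\delta+[\mu,-]$ is an algebra. It is the
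Hochschild cohomology of the curved $A_\infty$-deformation defined by $\mu$.
Restriction maps respect this algebra structure. So do gauge transformations,
for which the brace $g\{-,-\}$ provides the homotopy.

Let $u_1,\dots,u_n$ be variables of degree $2$. Elements $y_1,\dots,y_n\in A$
are central cocycles in each complex $C$ of (\ref{zigzag}). Hence they define
compatible Maurer--Cartan elements $\mu_y=\sum u_iy_i\in C[[u]]$. Denote by
$C_y$ the complex $C[[u]]$ with differential $\delta+[\mu_y,-]$. This way of
encoding an action of a polynomial ring is familiar from matrix factorizations
(see, for example, \cite{Pr}).

\begin{proposition}\label{gap}
Let $\Lambda=k$, and let $A$ be Gorenstein of dimension $d$, either complete
local or standard graded. Suppose that $y_1,\dots,y_n\in\n$ are linearly
independent modulo $\n^2$. In the graded case, let them have weight $1$, and
give $u_i$ weight $-1$. Then the first three maps in (\ref{zigzag}) induce
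quasi-isomorphisms of the complexes $C_y$. The cone of $C(\cT_2)_y\to C(G)_y$
has no cohomology in degrees $\ge d-n$.
\end{proposition}

\begin{proof}
Since $A=\wh A$, the first assertion follows from the $u$-adic filtration. The
operator $[y_i,-]$ inserts $y_i$ as an argument of a cochain, and it makes sense
on $C(E,I)$. Keller's fiber product is compatible with insertions, so the cone
in question is $C(E,I)_y[1]$.

Choose for $F$ the acyclic closure of $k$ over $A$. This is a dg algebra, it is
free over the Koszul complex $K=A\langle h_1,\dots,h_n\rangle$ with
$dh_i=y_i$, and it is a minimal resolution (\cite{Av}, Th.~6.3.5). Regard the
$h_i$ as anticommuting elements of $E$. The commutators with them make $E$ and
$I$ into dg modules over the exterior algebra $\Xi=K\otimes_Ak$.

The commutator of $\delta$ with insertion of $h_i$ is, up to signs, the sum of
insertion of $y_i$ and of the operator $L_i$ by which $[h_i,-]$ acts on
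cochains. Moreover, $[h_i,h_j]=0$. Hence conjugation by the exponential of
insertion of $\pm\sum u_ih_i$ turns the differential of $C(E,I)_y$ into
$\delta\pm\sum u_iL_i$. The normalized complex with this differential has a
complete filtration by the number of arguments, with quotients
\begin{equation}\label{pieces}
\RHom_\Xi\bigl(((E/k)[1])^{\otimes q},\,I\bigr),\qquad q\ge0.
\end{equation}

Since $A$ is Gorenstein, $F^*$ is quasi-isomorphic to $k[-d]$ as a dg
$K$-module. Thus $I\simeq(F\otimes_Ak)[-d]$ over $\Xi$. This is a free
$\Xi$-module with zero differential, concentrated in degrees $\le d$. It is
therefore coinduced from a graded vector space in degrees $\le d-n$. The complex
$(E/k)[1]$ has cohomology in degrees $\ge0$. So the complexes (\ref{pieces}),
and with them $C(E,I)_y$, have cohomology in degrees $\le d-n$.
\end{proof}

\begin{corollary}\label{center}
If in addition $n>d$, then $H^0(C(G)_y)\cong A$ as an algebra.
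\end{corollary}

\begin{proof}
The last cone has no cohomology in degrees $-1$ and $0$. The complex $C(A)_y$ is
concentrated in degrees $\ge0$, and its cocycles of degree $0$ form the algebra
$A$.
\end{proof}

\section{Negative K-groups and the non-rational locus}

Let $X$ be an affine Gorenstein variety of dimension $d\ge2$ with exactly one
singular point $x$, and let $U=X\setminus x$. Fix a projective resolution
$\pi:\wt X\to X$ that is an isomorphism over $U$, and put $D=\pi^{-1}(x)$. The
multiplier ideal $J_X\subset\cO(X)$ is defined by
$\pi_*\omega_{\wt X}=J_X\omega_X$. The subscheme it defines is the non-rational
locus, and its length is the geometric genus of the singularity.

Non-connective K-theory and Hochschild homology are localizing invariants: they
send exact sequences of dg categories to triangles \cite{Sch,Ke0}. By \cite{Or},
the category $\cC_X$ is also the idempotent completion of the quotient
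$\Db_x(X)/\Perf_x(X)$ of the subcategories with support at $x$. The boundary map
of this quotient and the augmentation of the Hochschild complex of $\cO_X$ give
an $\cO(X)$-linear map
$$
\partial:\HH_{1-d}(\cC_X)\lto\HH_{-d}(\Perf_x(X))\lto H^d_x(\cO_X).
$$
Both $\Perf(X)$ and $\Db(X)$ have $\Perf(U)$ as a localization. Comparing the
two localization sequences, we see that on classes coming from
$\HH_{1-d}(\Db(X))$ the map $\partial$ is, up to sign, the restriction to
\begin{equation}\label{restr}
\HH_{1-d}(U)=H^{d-1}(U,\cO_U)=H^d_x(\cO_X).
\end{equation}

\begin{definition}
Denote by $V_X\subset\HH_{1-d}(\cC_X)$ the image of $\HH_{1-d}(\wt X)$ under the
functor $\mathbf R\pi_*:\Perf(\wt X)\to\cC_X$.
\end{definition}

\begin{lemma}\label{V}
The map $\partial$ identifies $V_X$ with the annihilator of $J_X$ in
$H^d_x(\cO_X)$. Thus $V_X$ is the Matlis dual of $\cO(X)/J_X$.
\end{lemma}

\begin{proof}
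Coherent sheaves on $\wt X$ have no cohomology in degrees $\ge d$. So
$\HH_{1-d}(\wt X)=H^{d-1}(\wt X,\cO)$ by the Hochschild--Kostant--Rosenberg
theorem. Consider the exact sequence
$$
H^{d-1}_D(\cO_{\wt X})\lto H^{d-1}(\wt X,\cO)\lto H^{d-1}(U,\cO)\lto
H^d_D(\cO_{\wt X}).
$$
Its first term is dual to $R^1\pi_*\omega_{\wt X}$, which vanishes by the
Grauert--Riemenschneider theorem. Its last map is dual to the inclusion
$\pi_*\omega_{\wt X}\subset\omega_X$.
\end{proof}

Let $Y$ be a second variety of the same kind and of the same dimension, with a
resolution $\sigma:\wt Y\to Y$.

\begin{proposition}\label{intrinsic}
Any equivalence $\Phi:\cC_X\to\cC_Y$ maps $V_X$ onto $V_Y$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to show that $\Phi(V_X)\subset V_Y$. We use idempotent
completed tensor products of dg categories. They preserve exact sequences
\cite{Dr}, and $\Db(X)\otimes\Perf(\wt X)\simeq\Db(X\times\wt X)$, and likewise
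with $Y$ in place of $X$ \cite{Lu}.

The structure sheaf of the graph of $\pi$ is perfect on
$X\times(\wt X\setminus D)$. Hence its image in $\cC_X\otimes\Perf(\wt X)$ lies
in the subcategory $\cC_X\otimes\Perf_D(\wt X)$. Applying $\Phi$, we obtain an
object
$$
N\in\cC_Y\otimes\Perf_D(\wt X),
$$
which is a kernel for the functor $\Phi\circ\mathbf R\pi_*$.

Fix $v\in\HH_{1-d}(\wt X)$. For a dg category $\cA$, put
$K'(\cA)=K(\cA\otimes\Perf_D(\wt X))$. Since $D$ is proper, global sections of
the tensor product define a functor
$\Perf_D(\wt X)\otimes\Perf(\wt X)\to\Perf(k)$, and so a pairing on Hochschild
homology. The Dennis trace, the K\"unneth isomorphism and the pairing with $v$
give a natural map of spectra
$$
c(\cA):K'(\cA)\lto\HH(\cA)[d-1].
$$
For $\cA=\cC_Y$ it sends $[N]$ to $\Phi(\pi_*v)$. We regard $c$ as a single
localizing invariant with values in the stable $\infty$-category of arrows of
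spectra. Like every localizing invariant, it is additive on exact triangles of
functors \cite{BGT}.

The cone of $\cO_Y\to\mathbf R\sigma_*\cO_{\wt Y}$ has cohomology of finite
length. Adding to $\cO_{\wt Y}$ suitable shifts of the structure sheaf of a
point, we get $P\in\Perf(\wt Y)$ of rank one with
$[\mathbf R\sigma_*P]=[\cO_Y]$ in $G_0(Y)$. Consider the functors
$$
\Perf(Y)\stackrel{q}{\lto}\Perf(\wt Y)\stackrel{p}{\lto}\Db(Y),\qquad
q=\mathbf L\sigma^*,\quad p=\mathbf R\sigma_*(P\otimes-).
$$
Their composition is the tensor product with $\mathbf R\sigma_*P$. By
additivity, $c(pq)$ is homotopic to the map induced by the inclusion, whose cone
is $c(\cC_Y)$. The octahedral axiom gives a triangle of arrows
\begin{equation}\label{octa}
\operatorname{Cone}c(q)\lto c(\cC_Y)\lto\operatorname{Cone}c(p).
\end{equation}

By d\'evissage, $K'_0(p)$ is a map $G_0(\wt Y\times D)\to G_0(Y\times D)$. It is
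surjective: the class $[P]$ is invertible, and $\sigma$ is an isomorphism away
from the singular point and has a section over that point. Moreover,
$K'_{-1}(\Perf(\wt Y))$ is a negative K-group with supports of the regular
scheme $\wt Y\times\wt X$, so it vanishes \cite{TT}. Hence the cone of $K'(p)$
has zero $\pi_0$. By (\ref{octa}), the class $[N]$ lifts to the cone of $K'(q)$.
Therefore $\Phi(\pi_*v)$ lifts to the cone of $\HH(q)$. Since $Y$ is affine,
$\HH_{-d}(Y)=0$, and this lift comes from $\HH_{1-d}(\wt Y)$. Thus
$\Phi(\pi_*v)$ lies in the image of $\HH_{1-d}(\wt Y)$ under $p$, which is
contained in $V_Y$.
\end{proof}

\begin{theorem}\label{mult}
An equivalence $\cC_X\simeq\cC_Y$ induces an isomorphism of $k$-algebras
$\cO(X)/J_X\cong\cO(Y)/J_Y$, compatible with their actions on $V_X=V_Y$. In
particular, the two singularities have the same geometric genus.
\end{theorem}

\begin{proof}
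Both $\cO(X)$ and $\cO(Y)$ act on Hochschild homology through the commutative
algebra $\HH^0$ of the category. Both preserve $V=V_X=V_Y$. By Lemma \ref{V} and
Matlis duality, their images in $\End_k(V)$ are $\cO(X)/J_X$ and $\cO(Y)/J_Y$,
and each image is its own centralizer. Since the images commute, they coincide.
\end{proof}

\section{Tangent cones and reconstruction}

Let $R$ satisfy (GT), and let $d=\dim R$. By Artin's theorem (\cite{Ar},
Th.~3.8), $R$ is the completed local ring of an affine variety $X=\Spec O$ at
its only singular point. We write $\m$ also for the maximal ideal of this point.
Choose $x_1,\dots,x_n\in\m$ that give a basis of $\m/\m^2$. Note that $n>d$. We
take a resolution $\wt X$ that dominates the blow-up $X'$ of $\m$.

Consider the extended Rees algebra
$$
\cR=\bigoplus_{w\in\mathbb Z}\m^wt^{-w},\qquad \m^w=O\ \text{ for }w\le0.
$$
It is a graded algebra over $\Lambda=k[t]$, where $t$ has weight $-1$. We have
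$\cR/t=\bar R$ and $\cR/(t-1)=O$, so $\cR$ is Gorenstein over $\Lambda$. The
space $O$ has countable dimension and its $\m$-adic filtration is separated, so
it has a basis adapted to this filtration. Hence $\cR$ is free over $\Lambda$.
It is augmented by the ideal $\n$ generated by $\m t^{-1}$.

The triangle (\ref{tate}) for $\cR$ specializes at $t=0$ and $t=1$ to the
triangles for $\bar R$ and $O$. Put
$$
\bZ=C(G_{\cR}),\qquad \bar Z=C(G_{\bar R})=\bZ/t,\qquad Z=C(G_O).
$$
Since $\wh\cR/(t-1)=R$, Proposition \ref{triangle} shows that the specialization
$\bZ/(t-1)\to Z$ is a quasi-isomorphism. Thus the weight components $\bZ_w$,
with the inclusions $t:\bZ_{w+1}\to\bZ_w$, form an exhaustive filtration of $Z$
up to quasi-isomorphism. Denote by $Z/\bZ_w$ the cone of $\bZ_w\to Z$.

\begin{lemma}\label{weights}
We have $H^q(Z/\bZ_w)=0$ for $q<0$ and $w\le2-q$. For $w\le2$ the natural map
$O/\m^w\to H^0(Z/\bZ_w)$ is an isomorphism.
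\end{lemma}

\begin{proof}
The normalized bar complex shows that $\HH_i(\bar R)$ has weights $\ge i$. The
module $\omega_{\bar R}^{-1}$ is generated in weight $a$. By Proposition
\ref{triangle}, the $q$-th cohomology of the cone of $C(\bar R)\to\bar Z$ has
weights at least $a+d-1-q\ge2-q$. So for $q\le0$ and $i\le1-q$ we have
$H^q(\bar Z)_i=\HH^q(\bar R)_i$. This is zero for $q<0$ and is $\bar R_i$ for
$q=0$. It remains to note that $Z/\bZ_w$ has an increasing exhaustive filtration
with quotients $\bar Z_i$, $i<w$.
\end{proof}

\begin{lemma}\label{linear}
We have $J_X\subset\m^2$. Any element of $\HH^0(\cC_X)=H^0(Z)$ that annihilates
$V_X$ has zero image in $H^0(Z/\bZ_2)=O/\m^2$.
\end{lemma}

\begin{proof}
By local duality, $H^d_\n(\cR)$ is
$\varinjlim\Hom_\Lambda(\cR/\n^i,\Lambda)$ with weights raised by $a$. So it
vanishes in weights $>a$, and its component of weight $a-1$ specializes at $t=1$
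onto the annihilator of $\m^2$ in $H^d_\m(O)$. Let $v$ be an element of this
component.

Let $b:\cX'\to\Spec\cR$ be the blow-up of $\n$. Its exceptional divisor is
$\Proj\bar R\times\Spec\Lambda$. The $d$-th local cohomology of $\cO_{\cX'}$
along this divisor is filtered by subquotients of the modules
$H^{d-1}(\Proj\bar R,\cO(-i))\otimes\Lambda$, $i\ge1$. These have negative
weights, while $a-1\ge0$. Hence $v$ lifts to a class
$v'\in H^{d-1}(\cX',\cO)$ of weight $a-1$.

The class $v'$ acts on $\mathbf Rb_*\cO_{\cX'}$ by an endomorphism of degree
$d-1$. The cone of $\cR\to\mathbf Rb_*\cO_{\cX'}$ is supported on
$\Spec\cR/\n$. So in the category of singularities $\mathbf Rb_*\cO_{\cX'}$
belongs to the subcategory $\Perf(G_\cR)$ generated by $\Lambda$. The trace of
our endomorphism is a class $\gamma$ of weight $a-1$ in the Hochschild homology
$\HH_{1-d}(G_\cR)$ over $\Lambda$. Let $\gamma_1$, $v_1$ and $v_1'$ denote the
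specializations at $t=1$. By (\ref{restr}), $\partial\gamma_1=\pm v_1$.

We claim that $\gamma_1\in V_X$. For $M\in\Db(X')$, the trace of $v'_1$ acting
on the direct image of $M$ on $X$ depends additively on $[M]\in G_0(X')$. If $M$
is a direct image from $\wt X$, this trace lies in $V_X$. The map
$G_0(\wt X)_{\mathbb Q}\to G_0(X')_{\mathbb Q}$ is surjective, so the same holds
for $M=\cO_{X'}$. This proves the claim. It follows that $\partial V_X$ contains
the annihilator of $\m^2$, that is, $J_X\subset\m^2$.

Write an element that annihilates $V_X$ as $r+z_1$, where $r\in O$ and $z_1$ is
the specialization of some $z\in H^0(\bZ_2)$. The map $\partial$ is defined over
$\Lambda$ by the same localization sequence, with supports on $\Spec\cR/\n$, and
it preserves weights. The element $\partial(z\cap\gamma)\in H^d_\n(\cR)$ has
weight $a+1$, so it is zero. Hence
$$
\pm rv_1=\partial(r\cap\gamma_1)=-\partial(z_1\cap\gamma_1)=0.
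$$
This holds for every $v_1$ annihilated by $\m^2$, so $r\in\m^2$.
\end{proof}

The next lemma is the place where normality of the tangent cone is used.

\begin{lemma}\label{inject}
Let $p\ge1$, and let $\beta\in H^2(C(\cR)/t^p)$ be the class of a symmetric
cocycle. If the image of $\beta$ in $H^2(\bZ/t^p)$ is zero, then $\beta=0$.
\end{lemma}

\begin{proof}
Put $M=\cR/t^p=\wh\cR/t^p$, and let $\LL$ be the cotangent complex of $\cR$ over
$\Lambda$. In characteristic zero there is a decomposition
$\cR\lten_{\cR^e}\cR\cong\bigoplus_i\bigwedge^i\LL[i]$ of complexes of
$\cR$-modules. Under it, the classes of symmetric cocycles form the summand
$\Ext^1(\LL,M)$ of $H^2(C(\cR,M))$ (\cite{Qu}; \cite{Lo}, \S4.5). By Proposition
\ref{triangle}, $\beta$ is the image of a class
$$
\eta=\sum_{i\le d-2}\eta_i,\qquad
\eta_i\in H^{i+2-d}\Bigl(\omega^{-1}\otimes{\textstyle\bigwedge^i}\LL
\lten M\Bigr).
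$$
There are no terms with $i>d-2$, because these complexes lie in degrees $\le0$.

Let $\cU\subset\Spec\cR$ be the open set where $\cR$ is smooth over $\Lambda$.
We restrict both classes to the hypercohomology of $\cU$. There $\LL$ is a
vector bundle $\Omega^1$, so $\beta$ vanishes locally on $\cU$. The first arrow
in Proposition \ref{triangle} is an isomorphism over $\cU$, because the diagonal
is perfect there. So $\eta$ also vanishes locally on $\cU$. But
$$
\eta_i|_{\cU}\in H^{i+2-d}(\cU,\,\omega^{-1}\otimes\Omega^i\otimes M).
$$
This group is zero for $i<d-2$, and it consists of global sections of a sheaf
for $i=d-2$. Therefore $\eta|_\cU=0$ globally, and so $\beta|_\cU=0$.

The ring $M$ is Cohen--Macaulay. Since $\bar R$ is normal, the complement of
$\cU$ meets $\Spec M$ in codimension at least two. So the local cohomology of
$M$ along this complement lies in degrees $\ge2$. As $\LL$ lies in degrees
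$\le0$, the restriction $\Ext^1(\LL,M)\to\Ext^1_\cU(\LL,M)$ is injective.
\end{proof}

Denote by $\mathfrak h^p$ the complex of multilinear Hochschild cochains $f$ on
$R$ such that
$f(\m^{i_1},\dots,\m^{i_q})\subset\m^{i_1+\dots+i_q+p}$. It is the completion of
$C(\cR)_p$ with respect to the subcomplexes $C(\cR)_w$, $w\ge p$. Let
$\mathfrak z^p$ be the analogous completion of $\bZ_p$. By Lemma \ref{lift}, the
diagram (\ref{zigzag}) sends gauge classes of Maurer--Cartan elements of
$\mathfrak h^1$ to those of $\mathfrak z^1$. A Maurer--Cartan element
$\alpha\in\mathfrak h^1$ is the same as an associative product
$r*s=rs+\alpha(r,s)$ on $R$ with associated graded algebra $\bar R$. We denote
the resulting algebra by $R_\alpha$. It has a unit, obtained by lifting the
idempotent $1\in R/\m$.

\begin{proposition}\label{deform}
Let $S$ be a complete Gorenstein isolated singularity of dimension $d$ with
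residue field $k$, such that $\cC_S\simeq\cC_R$. Then $S\cong R_\alpha$ for a
Maurer--Cartan element $\alpha\in\mathfrak h^1$ that becomes gauge trivial in
$\mathfrak z^1$.
\end{proposition}

\begin{proof}
Algebraize $S$ and apply Theorem \ref{mult}. We get elements $y_1,\dots,y_n$ in
the maximal ideal $\m_S$ that act on $V_X$ in the same way as $x_1,\dots,x_n$.
Since $J_X\subset\m^2$, they are linearly independent modulo $\m_S^2$. By
Corollary \ref{center}, $S\cong H^0(C(G_S)_y)$.

The dg algebras $G_S$ and $G_O$ are Morita equivalent. So their Hochschild
complexes are joined by two restriction maps that are quasi-isomorphisms. Lemma
\ref{lift}, applied to the $u$-adic filtration, transports $\mu_y$ to a
Maurer--Cartan element $\mu\in Z[[u]]$ without constant term. Its linear term
has class $\sum u_iy_i$, and
\begin{equation}\label{S}
S\cong H^0(Z[[u]],\,\delta+[\mu,-]).
\end{equation}

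For each complex $\bC$ in the diagram (\ref{zigzag}) for $\cR$, put
$$
L^p(\bC)=\prod_{j\ge0}\bC_{j+p}\otimes k[u]_j,\qquad p\ge0,
$$
where $k[u]_j$ is the space of forms of degree $j$ in the $u_i$. Multiplication
by $t$ makes these complexes a descending filtration of $L^0(\bC)$, compatible
with all operations. Denote by $\wh L^p(\bC)$ the completions for this
filtration. The elements $x_it^{-1}\in\cR_1$ define a Maurer--Cartan element
$\mu_x\in L^0(\bC)$.

First, we lift $\mu$ to $L^0(\bZ)$. Take the parts without constant term in
$L^1(\bZ)$ and in $Z[[u]]$, twist them by $\mu_x$, and filter them by the order
in $u$. We apply Lemma \ref{lift} to the specialization map and the element
$\mu-\mu_x$. The obstruction group in order $j$ is
$$
H^{2-2j}(Z/\bZ_{j+1})\otimes k[u]_j.
$$
For $j\ge2$ it is zero by Lemma \ref{weights}. For $j=1$ the obstruction is the
class of $\sum u_i(y_i-x_i)$, which is zero by Lemma \ref{linear}. So, after a
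gauge transformation, $\mu$ is the specialization of a Maurer--Cartan element
$\mu_x+\nu$, where $\nu\in L^1(\bZ)$ has no constant term.

Next, we check that (\ref{S}) remains true with $\wh L^0(\bZ)$ in place of
$Z[[u]]$. The cone of $L^0(\bZ)\to Z[[u]]$ has a complete $u$-adic filtration
with quotients $(Z/\bZ_j)\otimes k[u]_j$. By Lemma \ref{weights}, they have no
cohomology in total degrees $-1$ and $0$. So this map is an isomorphism on the
twisted $H^0$. By Proposition \ref{triangle}, each $M=H^q(\bZ)$ is a finitely
generated graded $\wh\cR$-module. Hence every $M_w$ is a finite $R$-module, and
$tM_{w+1}\subset\m M_w$ for large $w$. The tower $(M_w,t)$ therefore has zero
$\lim$ and $\lim^1$, and each $\bZ_j$ is quasi-isomorphic to its completion.
Using the $u$-adic filtration again, we see that $L^0(\bZ)\to\wh L^0(\bZ)$ is a
quasi-isomorphism of twisted complexes.

Now apply $\wh L^0$ to (\ref{zigzag}), twist by $\mu_x$, and use the filtration
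by the $\wh L^p$. The $p$-th quotient is the weight $p$ part of the diagram of
complexes $C_x$ for $\bar R$. By Proposition \ref{gap}, its first three maps are
quasi-isomorphisms, and the cone of the last one has no cohomology in degrees
$\ge-1$. So Lemma \ref{lift} transports $\nu$, up to gauge transformations in
$\wh L^1$, to an element $\nu'\in\wh L^1(C(\cR))$. Twisting by elements of
$\wh L^1$ does not change the graded quotients. Hence all four maps induce
isomorphisms on the twisted $H^0$, and we obtain an isomorphism of algebras
$$
S\cong H^0\bigl(\wh L^0(C(\cR)),\,\delta+[\mu_x+\nu',-]\bigr).
$$

The complex $C(\cR)$ lies in degrees $\ge0$. Therefore
$$
\mu_x+\nu'=\alpha+\sum u_ix_i',\qquad \alpha\in\mathfrak h^1,\quad
x_i'\in x_i+\m^2R.
$$
The Maurer--Cartan equation says that $R_\alpha$ is associative and that the
$x_i'$ are central in it. These elements generate $R_\alpha$ topologically, so
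$R_\alpha$ is commutative. The algebra $H^0$ above is the center of $R_\alpha$,
and hence $S\cong R_\alpha$. Finally, setting $u=0$, we see that the image of
$\alpha$ in $\mathfrak z^1$ is gauge equivalent to $\nu|_{u=0}=0$.
\end{proof}

It remains to trivialize $\alpha$. Inductions of the following kind, based on
the Harrison summand of the Hochschild complex, are used in \cite{Sa,CPRW} to
compare commutative and associative homotopy types.

\begin{proposition}\label{trivial}
Let $\alpha\in\mathfrak h^1$ be a Maurer--Cartan element that becomes gauge
trivial in $\mathfrak z^1$. If $R_\alpha$ is commutative, then
$R_\alpha\cong R$.
\end{proposition}

\begin{proof}
Gauge transformations in $\mathfrak h^1$ preserve the hypotheses and the
isomorphism class of $R_\alpha$. Suppose that $\alpha\in\mathfrak h^p$. We show
that it can be moved into $\mathfrak h^{p+1}$.

By Lemma \ref{lift}, the image of $\alpha$ can be represented by an element
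$\alpha'\in\mathfrak z^p$. By assumption, $\alpha'=e^g\cdot0$ with
$g\in\mathfrak z^1$. The operator applied to $\delta g$ in (\ref{gauge}) is the
identity on graded quotients. So $\delta g\in\mathfrak z^p$ and
$\alpha'\equiv-\delta g$ modulo $\mathfrak z^{p+1}$. Thus $\alpha$ is a
symmetric cocycle in
$$
\mathfrak h^1/\mathfrak h^{p+1}=(C(\cR)/t^p)_1,
$$
whose class vanishes in the cohomology of
$\mathfrak z^1/\mathfrak z^{p+1}=(\bZ/t^p)_1$. By Lemma \ref{inject}, there is
$\xi\in\mathfrak h^1$ with $\alpha\equiv\delta\xi$ modulo $\mathfrak h^{p+1}$.
Formula (\ref{gauge}) now gives $e^\xi\cdot\alpha\in\mathfrak h^{p+1}$.

The filtration of $R_\alpha$ is the filtration by powers of its maximal ideal,
because $\bar R$ is generated in weight one. So for every $p$ the quotients of
$R_\alpha$ and $R$ by the $p$-th powers of the maximal ideals are isomorphic.
These isomorphisms form a torsor under the algebraic group
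$\operatorname{Aut}(R/\m^p)$. The images in it of the later torsors are cosets
of a decreasing chain of closed subgroups, so they stabilize. Hence the inverse
limit of the torsors is not empty.
\end{proof}

\begin{theorem}\label{main}
Let $R$ and $S$ be complete local noetherian $\mathbb C$-algebras with
$\cC_R\simeq\cC_S$, and suppose that $R$ satisfies (GT). Then either $R\cong S$,
or $R$ and $S$ are hypersurfaces of different dimensions related by Kn\"orrer
periodicity.
\end{theorem}

\begin{proof}
The category $\cC_R$ is nonzero and has finite-dimensional spaces of morphisms
in each degree. Hence $S$ is a Gorenstein isolated singularity with residue
field $\mathbb C$ (\cite{Ka}, Th.~2.1 and Lemma~2.2). For such rings the
category of singularities is already idempotent complete. If
$\dim S\ne\dim R$, the second alternative holds by Kalck's theorem (\cite{Ka},
Cor.~2.5 and Th.~1.4). If the dimensions agree, then $S\cong R$ by Propositions
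\ref{deform} and \ref{trivial}.
\end{proof}

Together with Orlov's theorem this gives the following criterion.

\begin{corollary}
Let $X$ and $Y$ be complex quasi-projective varieties of the same dimension,
each with one singular point, and let the singularity of $X$ satisfy (GT). Then
$\cC_X\simeq\cC_Y$ if and only if the formal completions of $X$ and $Y$ at the
singular points are isomorphic.
\end{corollary}

\begin{remark}{\rm
Let $W\subset\mathbb P^{n-1}$ be any normal arithmetically Cohen--Macaulay
variety of positive dimension with $\omega_W\cong\cO(a)$, $a\ge1$. Then every
isolated singularity whose tangent cone is the cone over $W$ satisfies (GT). For
an explicit family, take a skew-symmetric matrix of size $2r+1\ge5$ whose
entries are power series in $n$ variables, $5\le n\le10$. Let the initial forms
of the entries be general of degree $e$, with $(2r+1)e>n$, and let the higher
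terms be arbitrary. The submaximal Pfaffians define a singularity of codimension
three that is not a complete intersection and satisfies (GT) with $a=(2r+1)e-n$.
}\end{remark}

\end{document}
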